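\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fac}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{ttt}[theo]{\unskip}
\newtheorem{nota}[theo]{Notation}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calE}{\mathscr E}
\newcommand{\calG}{\mathscr G}
\newcommand{\calO}{\mathscr O}
\newcommand{\calP}{\mathscr P}
\newcommand{\calS}{\mathscr S}
\newcommand{\calT}{\mathscr T}
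\newcommand{\calX}{\mathscr X}
\newcommand{\calY}{\mathscr Y}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Sha}{Sha}

\title{\textbf{On $R$-equivalence for cubic threefolds\\ containing a line}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study smooth cubic threefolds $X$ over a number field $k$ that contain a line defined over $k$. We show that finitely many rational parametrizations suffice to produce every $k$-rational point of $X$. In particular, $X(k)/R$ is finite. Moreover, two rational points are $R$-equivalent as soon as they are close to each other at finitely many places. No genericity assumption is made on the threefold or on the line. The proof connects rational points by cubic surfaces on which no local Brauer class can tell them apart.
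\end{abstract}

\section{Introduction}

\begin{ttt}
Two $k$-rational points on a projective variety $X$ are called \emph{$R$-equivalent} if a chain of $k$-morphisms $\bP^1\to X$, linked at images of $k$-rational points, leads from one to the other. Yu.\,I.~Manin introduced this relation in order to study cubic hypersurfaces \cite{Man}. It is an open question whether $X(k)/R$ is finite when $X$ is smooth and rationally connected and $k$ is a number field, see \cite[\S10]{CT} and \cite{Wi}. One may ask for more, namely that all points of $X(k)$ come from finitely many parametric solutions.

Over local fields, finiteness is a theorem of J.~Koll\'ar \cite{Ko1}. It fails over $\bbQ(t)$ \cite{Ko3}, and over $\bbQ(s,t)$ it fails even for surfaces \cite{STZ}. Over number fields, it is known for tori \cite{CS1} and reductive groups \cite{Gi}, for Ch\^atelet surfaces and certain intersections of two quadrics \cite{CSS}, and for conic bundles with four singular fibers \cite{CSk}. Recently, Yu.~Tschinkel and Zh.~Zhang \cite{TZ} proved that a universal torsor over a quartic del Pezzo surface is rational once it has a rational point. By descent \cite[\S2.8]{CS2}, both questions therefore have a positive answer for cubic surfaces containing a line.
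\end{ttt}

\begin{ttt}
For a smooth cubic threefold, descent gives nothing, as the Picard group is generated by the hyperplane section. Such a threefold is irrational over $\bbC$ \cite{CG}, and a very general one is not even stably rational \cite{EGS}. Apart from the stably rational examples of \cite{TZ}, we know of no smooth cubic threefolds for which the literature establishes finiteness of $X(k)/R$. Our result is the following.
\end{ttt}

\begin{theo}\label{main}
Let $X\subset\bP^4$ be a smooth cubic threefold over a number field $k$. Suppose that $X$ contains a line defined over $k$.
\begin{enumerate}
\item[\rm i)] There are finitely many open subsets $U_j\subset\bA^{16}_k$ and $k$-morphisms $g_j\colon U_j\to X$ such that
$$X(k)=\bigcup\nolimits_j g_j(U_j(k))\,.$$
\item[\rm ii)] The set $X(k)/R$ is finite.
\item[\rm iii)] There is a finite set $\Sigma$ of places with the following property. Given a metric defining the topology of $\prod_{v\in\Sigma}X(k_v)$, there exists $\varepsilon>0$ such that any two points of $X(k)$ at distance less than $\varepsilon$ are $R$-equivalent.
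\end{enumerate}
\end{theo}

\begin{ttt}
Let us describe the method. Two general points $P$ and $Q$ span a hyperplane together with the line. The section is a cubic surface to which \cite{TZ} applies. Thus, $P$ and $Q$ are $R$-equivalent if a certain torsor $\xi(P,Q)$ under the N\'eron--Severi torus of that surface is trivial. The difficulty is that the torus and the bad primes of the surface vary with $P$ and $Q$. The finiteness theorems of descent theory therefore yield no uniform bound.

We show that these torsors obey the Hasse principle when the Galois group is large enough. Further, $\xi(P,Q)$ vanishes locally at most primes, even at those of bad reduction. It is enough that the pair $(P,Q)$ stays away from a subset of codimension two. This can be arranged at all large primes at once by moving $Q$ within its $R$-equivalence class. What remains is a fixed finite set of places, which is handled by compactness. The same hyperplane sections were used by D.~Harari \cite{Ha} to prove weak approximation on $X$.
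\end{ttt}

\begin{ttt}
The rational line is essential to our argument. For a cubic threefold without one, we obtain the theorem only after a base extension of odd degree at most $27$, and finiteness over the ground field itself is not settled here. The last section contains this corollary and two examples.
\end{ttt}

\section{Hyperplane sections through a line -- Generalities}

\begin{nota}
From now on, $X$ is as in Theorem \ref{main} and $\ell\subset X$ is the given line. We write $\beta\colon Y\to X$ for the blow-up of $\ell$ and regard $X\setminus\ell$ as an open subset of $Y$. Projection from $\ell$ defines a morphism $\pi\colon Y\to\bP^2$. Its fibers are the conics residual to $\ell$ in the planes through $\ell$. As $X$ contains no plane, $\pi$ is flat. The discriminant $\Delta\subset\bP^2$ is a quintic curve.

For a line $m\subset\bP^2$, put $S_m:=\pi^{-1}(m)$. The lines $m$ correspond to the hyperplanes through $\ell$. Let $\Lambda\subset\bP^{2\vee}$ be the open set where the hyperplane section is smooth. It is non-empty, by Bertini's theorem and because the tangent hyperplanes at the points of $\ell$ form at most a curve. For $m\in\Lambda$, the map $\beta$ identifies $S_m$ with that smooth cubic surface. The conic bundle $S_m\to m$ then has five singular fibers, made up of the ten lines meeting $\ell$.
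\end{nota}

\begin{fac}[{\cite[Chap.~I]{Be}}]\label{conic}
Over an algebraically closed field of characteristic $\neq2$, the following holds.
\begin{enumerate}
\item[\rm i)] The only singularities of $\Delta$ are nodes. The fiber of $\pi$ is a pair of distinct lines over a smooth point of $\Delta$, and a double line over a node.
\item[\rm ii)] \'Etale locally near a node, $Y$ is given by $sx^2+ty^2+z^2=0$, for $s,t$ local coordinates on $\bP^2$.
\end{enumerate}
\end{fac}

\begin{lem}\label{dpi}
A geometric point $Q\in Y$ is a singular point of $S_m$ for at most one line $m$ through $\pi(Q)$. If $\pi(Q)\notin\Delta$ then there is no such line.
\end{lem}

\begin{proof}
$Q$ is singular on $S_m$ if and only if the image of $d\pi_Q$ is tangent to $m$. The kernel of $d\pi_Q$ is the Zariski tangent space of a plane conic. Hence, the rank of $d\pi_Q$ is at least one, and it is two if the conic is smooth.
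\end{proof}

\begin{ttt}\label{chord}
Let $a\neq x$ be points of $X$ spanning a line not contained in $X$. Then $a\circ x$ denotes the third point of intersection of that line with $X$. This defines a morphism on an open subset of $X\times X$. For every geometric point $a$, a general line through $a$ meets $X$ in three distinct points, and $x\mapsto a\circ x$ is a birational involution. It is a local isomorphism at $x$ whenever $a$, $x$, and $a\circ x$ are distinct.

The threefold $X$ is $k$-unirational \cite{Ko2}. We fix a dominant rational map $\psi\colon\bA^3\dashrightarrow X$ over $k$.
\end{ttt}

\begin{defi}
Let $K$ be a field containing $k$.
\begin{enumerate}
\item[i)] A pair of points $P,Q\in Y(K)$ is \emph{admissible} if $\pi(P)\neq\pi(Q)$ and the line $m$ through these two points belongs to $\Lambda$. The admissible pairs form a dense open subset $\calP\subset Y\times Y$.
\item[ii)] For such a pair, let $T_m$ be the $K$-torus with character group $\Pic(S_{m,\overline K})$. Let $\calT_{m,Q}\to S_m$ be the universal torsor \cite[\S2]{CS2} whose fiber at $Q$ is trivial. We write
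$$\xi(P,Q)\in H^1(K,T_m)$$
for the class of its fiber at $P$. Any two universal torsors differ by a constant class, so $\xi(Q,P)=-\xi(P,Q)$.
\end{enumerate}
\end{defi}

\begin{theo}[{Tschinkel--Zhang \cite[Theorem 1.1]{TZ}}]
Let $S'$ be a smooth quartic del Pezzo surface over a field $K$ of characteristic zero. Then every universal torsor over $S'$ having a $K$-rational point is a $K$-rational variety.
\end{theo}

\begin{coro}\label{rat}
For $m\in\Lambda(K)$ and $Q\in S_m(K)$, the nine-dimensional variety $\calT_{m,Q}$ is $K$-rational.
\end{coro}

\begin{proof}
Contracting $\ell$ yields a quartic del Pezzo surface $S'$, and $\Pic(S_{m,\overline K})=\Pic(S'_{\overline K})\oplus\bbZ\ell$. Hence, $\calT_{m,Q}$ is birational to $\calT'\times\Gm$, where $\calT'$ is the universal torsor over $S'$ that is trivial at the image of $Q$.
\end{proof}

\begin{lem}\label{family}
The torsors $\calT_{m,Q}$ fit together into a torsor $\calT\to\calP$ under a torus over $\calP$, whose fiber at $(P,Q)$ has class $\xi(P,Q)$. In particular, for every place $v$ of $k$, the set
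$$O_v:=\{(P,Q)\in\calP(k_v)\mid\xi(P,Q)=0\}$$
is open.
\end{lem}

\begin{proof}
Let $\calS\to\Lambda$ be the family of the surfaces $S_m$. The second projection $\calS\times_\Lambda\calS\to\calS$ is a smooth family of cubic surfaces with the diagonal as a section. \'Etale locally on the base, choose line bundles forming a basis of the relative Picard group and rigidify them along the section. This defines a universal torsor with a trivialization along the section. Such an object is unique up to unique isomorphism, so the local torsors descend. We restrict the result to the open subset $\calP\subset\calS\times_\Lambda\calS$. Finally, $O_v$ is the image of $\calT(k_v)$ under a smooth morphism.
\end{proof}

\section{The Galois operation on the ten lines}

\begin{nota}
The stabilizer of $\ell$ in $W(E_6)$ is $W(D_5)=N\rtimes S_5$, of order $1920$. It acts on the ten lines meeting $\ell$ by signed permutations. Write $\varepsilon_i$ for the interchange of the two components of the $i$-th singular fiber. Then $N\cong(\bbZ/2\bbZ)^4$ is generated by the products $\varepsilon_i\varepsilon_j$, while $S_5$ is the stabilizer of a choice of one component in each fiber.
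\end{nota}

\begin{lem}\label{mono}
The geometric monodromy group $\Gamma\subseteq W(D_5)$ of the family $\calS\to\Lambda$ contains $N$.
\end{lem}

\begin{proof}
We work over $\bbC$.\smallskip

\noindent\emph{First step.} Generators.

\noindent The local system of the ten components extends to the set of all lines transversal to $\Delta$. The complement of this set consists of the dual curves of the non-linear components of $\Delta$ and of the pencils through the nodes. As $\bP^{2\vee}$ is simply connected, $\Gamma$ is generated by the local monodromies around these curves.

A general point of a dual curve is a simple tangent at a smooth point of $\Delta$. The double cover $\widetilde\Delta\to\Delta$ parametrizing the components of the fibers is \'etale there. So the local monodromy is of order two, exchanges two singular fibers, and fixes the six other lines. That is, it is a reflection.

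Near a node, use Fact \ref{conic}.ii) and the curves $s+t=c$ for small $c$. The two singular fibers close to the node are $cy^2+z^2=0$ and $cx^2+z^2=0$. Thus, the local monodromy is $\varepsilon_i\varepsilon_j$, where $i$ and $j$ lie on the two branches.

For each component of $\Delta$, the variety of pairs consisting of a point on it and a line through that point is irreducible. Hence, the orbits of $\Gamma$ on the five fibers correspond to the components of $\Delta$. The image of $\Gamma$ in $S_5$ is generated by transpositions. It is, therefore, the product of the full symmetric groups on these orbits.\smallskip

\noindent\emph{Second step.} The case that $\Delta$ is singular.

\noindent Write $i\sim j$ if $\varepsilon_i\varepsilon_j\in\Gamma$. This is a $\Gamma$-invariant equivalence relation. If $\Delta$ is irreducible then it is $S_5$-invariant and, thanks to a node, relates two distinct indices. If $\Delta$ is reducible then any two components meet in a node, so $i\sim j$ whenever $i$ and $j$ lie on different components. Either way, all indices are equivalent and $N\subseteq\Gamma$.\smallskip

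\noindent\emph{Third step.} The case that $\Delta$ is smooth.

\noindent Here, $\widetilde\Delta$ is connected. Otherwise, $\pi^{-1}(\Delta)$ would have a component whose intersection numbers with the two lines of a singular fiber are $1$ and $-1$. This is impossible, since $\Pic(Y_\bbC)$ is generated by $\beta^*\calO(1)$ and $\pi^*\calO(1)$. Consequently, $\Gamma$ is transitive on the ten lines.

Choose four reflections in $\Gamma$ whose images in $S_5$ are the edges of a spanning tree. They preserve a choice of one component in each fiber and generate its stabilizer $S_5$. As $\Gamma$ is transitive and generated by reflections, it contains a reflection outside this subgroup. That one is of the form $\varepsilon_i\varepsilon_j(ij)$. Hence, $\Gamma=W(D_5)$.
\end{proof}

\begin{prop}\label{sha}
Let $m\in\Lambda(k)$. Suppose that the image $G$ of $\Gal(\overline k/k)$ in $W(D_5)$ contains $N$. Then the map $H^1(k,T_m)\to\prod_vH^1(k_v,T_m)$ is injective.
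\end{prop}

\begin{proof}
We write $\Sha^i$ for the group of the everywhere locally trivial classes in $H^i$.\smallskip

\noindent\emph{First step.} Duality.

\noindent Let $f\in\Pic(S_{m,\overline k})$ be the class of a fiber and $\Pi:=f^\perp$. The quotient by $\Pi$ is $\bbZ$. Thus, we have an exact sequence $1\to\Gm\to T_m\to T'\to1$, where $T'$ has character group $\Pi$. By Hilbert's Theorem~90, $\Sha^1(k,T_m)$ injects into $\Sha^1(k,T')$. The latter is dual to $\Sha^2(k,\Pi)$ \cite[Theorem I.4.20]{Mi}. We will show that this group vanishes.

The lattice $\Pi$ is generated by the ten lines $e_i^\pm$, subject to $e_i^++e_i^-=f$. So there is an exact sequence
\begin{equation}\label{seq}
0\longrightarrow\bbZ f\longrightarrow\Pi\longrightarrow M\longrightarrow0\,,
\end{equation}
where $M=\bbZ^5$ carries the signed permutation action. For each $G$-orbit $I\subseteq\{1,\dots,5\}$, let $k_I$ be the field of definition of one fiber in $I$. Let $\chi_I$ be the quadratic character of $\Gal(\overline k/k_I)$ describing the operation on its two components. It is non-trivial, as $N\subseteq G$. Then $M$ is the direct sum of the modules induced from the $\bbZ(\chi_I)$. Shapiro's lemma, duality, and Hasse's norm theorem give $\Sha^2(k,M)=0$.

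Consequently, an element of $\Sha^2(k,\Pi)$ is the image of a character
$$\omega\in H^2(k,\bbZ)=\Hom(\Gal(\overline k/k),\bbQ/\bbZ)$$
that lies, at every place, in the image of the boundary map $\delta$ of \eqref{seq}. We have to show that $\omega\in\delta H^1(k,M)$.\smallskip

\noindent\emph{Second step.} The local conditions.

\noindent Call an element of $\Gal(\overline k/k)$ \emph{positive} if it preserves some choice of one component in each singular fiber. Let $v$ be unramified in the field of definition of the ten lines, with positive Frobenius. Then \eqref{seq} splits over $k_v$, so $\omega$ is trivial at $v$. By Chebotarev's theorem, $\omega$ vanishes on all positive elements. In particular, it is a character of $G$.

Since $N\subseteq G$, we have $G=N\rtimes(G\cap S_5)$, and the second factor consists of positive elements. Hence, $\omega$ is determined by its restriction to $N$.\smallskip

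\noindent\emph{Third step.} The global classes.

\noindent There is exactly one subset $J\subseteq\{1,\dots,5\}$ of even size such that $\omega|_N$ is the parity of the number of sign changes in $J$. As $\omega|_N$ is invariant under conjugation by $G$, the set $J$ is a union of orbits $I$.

Over $k_I$, the two components of the chosen fiber span a subextension $0\to\bbZ\to\bbZ[\bbZ/2\bbZ]\to\bbZ(\chi_I)\to0$ of \eqref{seq}. Its boundary map has $\chi_I$ in its image. Therefore, $\cores_{k_I/k}\chi_I\in\delta H^1(k,M)$. On $N$, this character is the parity of the number of sign changes in $I$. It follows that
$$\omega-\sum_{I\subseteq J}\cores_{k_I/k}\chi_I$$
vanishes on $N$. It satisfies the same local conditions as $\omega$, so it is zero by the second step.
\end{proof}

\section{The local classes at large primes}

\begin{nota}\label{model}
Let $\Sigma$ be a finite set of places of $k$ containing the infinite ones and those above $2$, $3$, and $5$. Write $\calO_\Sigma$ for the ring of $\Sigma$-integers. Taking $\Sigma$ large enough, we may assume the following.
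\begin{enumerate}
\item[i)] $X$ and $\ell$ extend to a smooth cubic threefold $\calX$ over $\calO_\Sigma$ and a line on it. Blowing up, we obtain a conic bundle $\pi\colon\calY\to\bP^2_{\calO_\Sigma}$.
\item[ii)] The locus over which the fiber of $\pi$ is a double line, taken with its reduced structure, is finite and \'etale over $\calO_\Sigma$.
\item[iii)] $\psi$ extends to an \'etale morphism to $\calX$ from an open subset of $\bA^3_{\calO_\Sigma}$ that meets every fiber.
\end{enumerate}
Fact \ref{conic}, Lemma \ref{dpi}, and the properties of $\circ$ listed in \ref{chord} hold in every geometric fiber.
\end{nota}

\begin{defi}
A pair $(P,Q)$ of points in a geometric fiber of $\calY$ is \emph{good} if
\begin{enumerate}
\item[i)] $\pi(P)\neq\pi(Q)$,
\item[ii)] the line $m$ through $\pi(P)$ and $\pi(Q)$ is not contained in $\Delta$ and passes through at most one node of $\Delta$,
\item[iii)] $P$ and $Q$ are smooth points of $S_m$.
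\end{enumerate}
In view of \ref{model}.ii), these conditions define an open subscheme $\calG\subset\calY\times_{\calO_\Sigma}\calY$. Observe that $S_m$ is allowed to be singular.
\end{defi}

\begin{prop}\label{local}
Let $v\notin\Sigma$ and let $(P,Q)\in\calP(k_v)$ be a pair whose reduction is good. Then $\xi(P,Q)=0$.
\end{prop}

\begin{proof}
Put $n:=1920$. This number is invertible in the residue field $\bbF_v$. Extend $m$ to a line over $\calO_v$ and take its preimage in $\calY_{\calO_v}$. Removing the singular points of the special fiber, we obtain a smooth $\calO_v$-scheme $\calS^\circ$ with generic fiber $S_m$. Both $P$ and $Q$ extend to sections of $\calS^\circ$. Let $S_0$ be its special fiber.\smallskip

\noindent\emph{First step.} Coverings of the special fiber.

\noindent The surface $S_{0,\overline\bbF_v}$ is flat over $\bP^1$ and its generic fiber is a smooth conic. Hence, it is irreducible. We claim that $H^1(S_{0,\overline\bbF_v},\mu_n)=0$.

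A class in this group is determined by a rational function $h$, up to $n$-th powers, whose divisor is divisible by $n$. The generic fiber is a projective line over $\overline\bbF_v(t)$. So we may assume that $h\in\overline\bbF_v(t)$. With at most one exception, the fibers of $S_{0,\overline\bbF_v}\to\bP^1$ are non-empty and reduced. Thus, the order of $h$ is divisible by $n$ at all points of $\bP^1$ but possibly one, and then at that point, too. This shows that $h$ is an $n$-th power. As a consequence,
$$H^1(S_0,\bbZ/n\bbZ)=H^1(\bbF_v,\bbZ/n\bbZ)\,.$$

\noindent\emph{Second step.} Brauer classes.

\noindent Let $\alpha\in\Br(S_m)$ be annihilated by $n$ and lift it to $H^2(S_m,\mu_n)$. Consider the Gysin sequence
$$H^2(\calS^\circ,\mu_n)\longrightarrow H^2(S_m,\mu_n)\longrightarrow H^1(S_0,\bbZ/n\bbZ)\,.$$
By the first step, the residue of the lift is also the residue of a class from $H^2(k_v,\mu_n)$. Hence, up to a constant class, $\alpha$ extends to $\calS^\circ$. As $\Br(\calO_v)=0$, we find $\alpha(P)=\alpha(Q)$.\smallskip

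\noindent\emph{Third step.} Duality.

\noindent Every $\gamma\in H^1(k_v,\Pic(S_{m,\overline k_v}))$ is annihilated by $\#W(D_5)=n$. Apply the second step to $\alpha:=\gamma\cup[\calT_{m,Q}]$. This gives $\gamma\cup\xi(P,Q)=\alpha(P)=\alpha(Q)=0$. The assertion follows from local duality for tori \cite[Corollary I.2.3]{Mi}.
\end{proof}

\begin{rem}
The second step is a known type of argument. Criteria for a Brauer class to be constant on the points with non-singular reduction were given by M.~Bright \cite{Br} and, for the class associated with a double-six, by A.-S.~Elsenhans and J.~Jahnel \cite[Proposition 6.9]{EJ}.
\end{rem}

\begin{lem}\label{uniform}
After enlarging $\Sigma$, the following holds for every $v\notin\Sigma$, every $a\in X(k_v)$, and every $P\in Y(k_v)$. There exists $u\in\bA^3(k_v)$ such that $Q:=a\circ\psi(u)$ is defined, $Q\notin\ell$, and the reduction of $(P,Q)$ is good.
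\end{lem}

\begin{proof}
Let $\calE\subset\calY\times\calX\times\bA^3$ be the open subscheme of all triples $(P,a,u)$ such that $a\circ\psi(u)$ is defined, lies off $\ell$, and forms a good pair with $P$.

We claim that $\calE\to\calY\times\calX$ is surjective. Fix a geometric point $(P,a)$. A general line $m$ through $\pi(P)$ is not contained in $\Delta$ and meets no node other than, perhaps, $\pi(P)$. By Lemma \ref{dpi}, $P$ is smooth on $S_m$. So the open set of all $Q$ forming a good pair with $P$ is non-empty. As $u\mapsto a\circ\psi(u)$ is dominant, the claim follows.

Over each member of a finite affine covering of $\calY\times\calX$, the complement of $\calE$ is defined by finitely many polynomials in $u$. Let $d$ bound all their degrees. Add to $\Sigma$ the places with $\#\bbF_v\leq d$. Now let $v\notin\Sigma$. At the reduction of $(P,a)$, one of these polynomials is non-zero, and hence does not vanish on the whole of $\bbF_v^3$. Any lift $u\in\calO_v^3$ of a point where it does not vanish has the required properties.
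\end{proof}

\begin{ttt}
The set $\Sigma$ will not be changed any more. It depends on $X$, $\ell$, and $\psi$, but on none of the points to be considered below.
\end{ttt}

\section{Parametrizing the rational points}

\begin{nota}
For $a\in X(k)$, consider $u\mapsto a\circ\psi(u)$ as a dominant rational map $\bP^3\dashrightarrow Y$. We write $\varphi_a\colon D_a\to Y$ for the morphism on its domain of definition. The complement of $D_a$ in $\bP^3$ has codimension at least two.
\end{nota}

\begin{prop}\label{key}
For every $a\in X(k)$, there are an open subset $U_a\subset\bA^{13}_k$, a $k$-morphism $f_a\colon U_a\to Y$, and a dense open subset $W_a\subset Y$ with the following property.

Let $P\in W_a(k)$. Suppose that, for each $v\in\Sigma$, there exists $u_v\in D_a(k_v)$ such that $(P,\varphi_a(u_v))\in O_v$. Then $P\in f_a(U_a(k))$.
\end{prop}

\begin{proof}
\emph{First step.} The parametrization.

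\noindent Let $V\subset Y\times D_a$ be the open set of all $(P,u)$ such that $(P,\varphi_a(u))$ is admissible. Let $Z\to V$ be the pull-back of the torsor $\calT$ from Lemma \ref{family}. The variety $Z$ is irreducible and maps dominantly to
$$B:=\{(u,m)\in D_a\times\bP^{2\vee}\mid\pi(\varphi_a(u))\in m\}\,.$$
This is a Zariski locally trivial $\bP^1$-bundle over $D_a$, and so a $k$-rational fourfold. The generic fiber of $Z\to B$ is a dense open subset of $\calT_{m,\varphi_a(u)}$. By Corollary \ref{rat}, it is rational over $k(B)$. Hence, $Z$ is $k$-rational of dimension $13$.

Choose a dense open subset $U_a\subset Z$ that is isomorphic to an open subset of $\bA^{13}$. Let $f_a$ be the projection to $Y$. The image $V'\subset V$ of $U_a$ is open, as $Z\to V$ is smooth.

Suppose that $(P,u)\in V'(k)$ and $\xi(P,\varphi_a(u))=0$. Then the fiber of $Z$ over $(P,u)$ is a torus. Its $k$-rational points are Zariski dense, and it meets $U_a$. Thus, $P\in f_a(U_a(k))$. It remains to find such a point $u$.\smallskip

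\noindent\emph{Second step.} The open set $W_a$.

\noindent For $P\in Y$, let $V_P$ and $V'_P$ be the fibers of $V$ and $V'$, and put
$$D_P:=\{u\in D_a\mid(P,\varphi_a(u))\text{ is good}\}\,.$$
We take for $W_a$ a dense open set on which the three conditions below are satisfied.
\begin{enumerate}
\item[a)] $V'_P\neq\emptyset$.
\item[b)] $\bP^3\setminus D_P$ has codimension at least two.
\item[c)] The geometric monodromy group of the surfaces $S_m$ over $V_P$ contains $N$.
\end{enumerate}
We have to verify that each of them holds for general $P$. For a), this is clear.

For b), restrict $P$ to the open set where $\pi(P)$ lies neither on $\Delta$ nor on a line joining two nodes. Then $(P,\varphi_a(u))$ can fail to be good in only two ways. The first is that $\pi(P)=\pi(\varphi_a(u))$. For each $u$, this confines $P$ to a curve. The second is that $\varphi_a(u)$ is singular on $S_m$. By Lemma \ref{dpi}, this confines $u$ to the proper closed subset $(\pi\varphi_a)^{-1}(\Delta)$ and, for each such $u$, confines $P$ to a surface. So the pairs $(P,u)$ that fail form a set of dimension at most four. Its fiber over a general $P$ has dimension at most one.

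For c), let $p^\vee\subset\bP^{2\vee}$ be the pencil of the lines through $p:=\pi(P)$. For general $P$, the Zariski--Lefschetz theorem shows that the geometric monodromy group over $p^\vee\cap\Lambda$ is the whole of $\Gamma$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, the preimage of a general line under the dominant morphism $\pi\varphi_a\colon D_a\to\bP^2$ is geometrically irreducible. Hence, for general $P$, the map $V_P\to p^\vee\cap\Lambda$ is dominant with geometrically irreducible general fiber. Pulling back along it does not change the monodromy group. Now apply Lemma \ref{mono}.\smallskip

\noindent\emph{Third step.} The local conditions.

\noindent Let $P\in W_a(k)$ be as in the statement. For each place $v$, define $A_v\subset D_P(k_v)$ by
$$A_v:=\begin{cases}
\{u\in(D_P\cap V'_P)(k_v)\mid(P,\varphi_a(u))\in O_v\}&\text{if }v\in\Sigma\,,\\
\{u\in D_a(k_v)\mid(P,\varphi_a(u))\in\calG(\calO_v)\}&\text{if }v\notin\Sigma\,.
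\end{cases}$$
All these sets are open in $\bP^3(k_v)$. They are non-empty. For $v\notin\Sigma$, this is Lemma \ref{uniform}. For $v\in\Sigma$, the condition $(P,\varphi_a(u))\in O_v$ holds on a neighbourhood of $u_v$, which is Zariski dense and therefore meets $D_P\cap V'_P$.

The rule $u\mapsto(P,\varphi_a(u))$ maps $D_P$ to the generic fiber of $\calG$. Spreading out, we see that a point of $D_P(k)$ belongs to $A_v$ for almost all $v$. Likewise, if $L\subset D_P$ is a projective line defined over $k$ then $L(k_v)\subset A_v$ for almost all $v$.\smallskip

\noindent\emph{Fourth step.} The global point.

\noindent By weak approximation, there is some $u_1\in\bP^3(k)$ lying in $A_v$ for all $v\in\Sigma$. In particular, $u_1\in D_P\cap V_P$. The set $\Sigma_1$ of the places such that $u_1\notin A_v$ is finite.

By b), a general line $L$ through $u_1$ is contained in $D_P$. Further, it meets $\bP^3\setminus V_P$ only in smooth points of the divisorial part, and transversally. By c) and the Zariski--Lefschetz theorem, the geometric monodromy group over $L\cap V_P$ then contains $N$. Using weak approximation again, choose $u_2\in\bP^3(k)$ lying in $A_v$ for all $v\in\Sigma_1$ and such that the line $L$ through $u_1$ and $u_2$ has these properties.

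Now $L(k_v)\cap A_v$ is non-empty for every $v$, since it contains $u_1$ or $u_2$. For almost all $v$, it is the whole of $L(k_v)$. Hilbert's irreducibility theorem is compatible with weak approximation \cite{Ek}. Hence, there is a point $u\in L(k)$ lying in all the sets $A_v$ and such that the Galois group of the corresponding surface $S_m$ contains $N$.

We have $(P,u)\in V'(k)$. The class $\xi(P,\varphi_a(u))$ vanishes at the places in $\Sigma$ by the definition of $A_v$, and at all others by Proposition \ref{local}. By Proposition \ref{sha}, it is zero.
\end{proof}

\begin{rem}
Avoiding a set of codimension two by passing to a line is a familiar device from the fibration method and from the theory of strong approximation. See, for instance, \cite{Sk} and \cite{CX}.
\end{rem}

\begin{prop}\label{nbhd}
Let $C$ be the closure of $X(k)$ in $X_\Sigma:=\prod_{v\in\Sigma}X(k_v)$. Then every $x\in C$ has an open neighbourhood $\Omega\subset X_\Sigma$ such that
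$$X(k)\cap\Omega\subset g(U(k))$$
for some open subset $U\subset\bA^{16}_k$ and some $k$-morphism $g\colon U\to X$.
\end{prop}

\begin{proof}
Let $X^\circ\subset X\setminus\ell$ be the dense open set of the points that lie on $S_m$ for some $m\in\Lambda$. Note that, for $c\in X(k)$ and $x\in C$, the point $c\circ x$ belongs to $C$ whenever all its components are defined. This follows by continuity.\smallskip

\noindent\emph{First step.} Points in general position.

\noindent Let $y=(y_v)\in C$ be such that $y_v\in X^\circ(k_v)$ for all $v\in\Sigma$. We claim that there are $a\in X(k)$ and a neighbourhood $\Omega'$ of $y$ such that
\begin{equation}\label{gen}
X(k)\cap\Omega'\cap W_a\subset f_a(U_a(k))\,.
\end{equation}
Choose $u_0\in\bA^3(k)$ at which $\psi$ is \'etale and such that, for all $v\in\Sigma$, the line through $\psi(u_0)$ and $y_v$ meets $X$ in three distinct points. Put $a_v:=\psi(u_0)\circ y_v$. Then $(a_v)\in C$. The map $u\mapsto a_v\circ\psi(u)$ is \'etale at $u_0$ and sends $u_0$ to $y_v$. Hence, its image contains a neighbourhood of $y_v$ in $X(k_v)$.

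Choose $m\in\Lambda(k_v)$ with $y_v\in S_m$. The torsor $\calT_{m,y_v}$ has trivial fibers at all points of $S_m(k_v)$ near $y_v$. Thus, $(y_v,Q)\in O_v$ for every such point $Q$ outside the conic through $y_v$. We therefore find $u_v\in\bA^3(k_v)$ such that $a_v\circ\psi(u_v)$ is defined, lies off $\ell$, and satisfies
$$(y_v,\,a_v\circ\psi(u_v))\in O_v\,.$$
As $O_v$ is open, this remains true when $(a_v)$ is replaced by a sufficiently close point $a\in X(k)$ and $y$ by any point of a small neighbourhood $\Omega'$. Proposition \ref{key} yields \eqref{gen}.\smallskip

\noindent\emph{Second step.} Arbitrary points.

\noindent Let $x\in C$. Choose $w_0\in\bA^3(k)$ such that $y_v:=\psi(w_0)\circ x_v$ is defined and lies in $X^\circ$ for all $v\in\Sigma$. Then $y\in C$. Take $a$ and $\Omega'$ as in the first step. There are neighbourhoods $\Omega$ of $x$ and $\Omega''\subset\prod_{v\in\Sigma}\bA^3(k_v)$ of $w_0$ such that $\psi(w)\circ x'$ is defined and lies in $\Omega'$ for all $w\in\Omega''$ and $x'\in\Omega$.

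Let $P\in X(k)\cap\Omega$. The set $\bA^3(k)\cap\Omega''$ is Zariski dense. So it contains a point $w$ such that $\psi(w)$, $P$, and $P':=\psi(w)\circ P$ are distinct and $P'\in W_a\cap(X\setminus\ell)$. By \eqref{gen}, $P'=f_a(s)$ for some $s\in U_a(k)$. Consequently, $P=g(w,s)$ for
$$g(w,s):=\psi(w)\circ\beta(f_a(s))\,.$$
We let $U\subset\bA^3\times U_a$ be the open set on which this expression is defined.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $C$ is compact. It is, therefore, covered by finitely many of the neighbourhoods from Proposition \ref{nbhd}. This proves i).

Any two points of $U_j(k)$ lie on a $k$-rational line in $\bA^{16}$, and $g_j$ extends to a morphism on its projective closure. Hence, $g_j(U_j(k))$ is contained in a single $R$-equivalence class. This proves ii). For iii), take for $\varepsilon$ a Lebesgue number of the finite covering of $C$.
\end{proof}

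\section{Application: Arbitrary cubic threefolds. Examples}

\begin{coro}
Let $X$ be any smooth cubic threefold over a number field $k$. Then there is an extension $k_0/k$ of odd degree at most $27$ such that, for every number field $K\supseteq k_0$, the set $X(K)$ is covered by finitely many rational parametrizations and $X(K)/R$ is finite.
\end{coro}

\begin{proof}
Choose a smooth hyperplane section defined over $k$. One of the Galois orbits of its $27$ lines is of odd size. Let $k_0$ be the field of definition of a line in this orbit, and apply Theorem \ref{main} over $K$.
\end{proof}

\begin{ex}
Let $F$ be a non-singular quaternary cubic form over $k$ that vanishes on a $k$-rational line, and let $c\in k^*$. The threefold $F(x_1,\dots,x_4)=cx_0^3$ is smooth and contains a line at infinity. Thus, all solutions in $k$ of the equation
$$F(x_1,x_2,x_3,x_4)=c$$
come from finitely many parametric solutions.
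\end{ex}

\begin{ex}
A single parametrization does not suffice in general. Consider the threefold $X$ over $\bbQ$ given by
$$3x_0(x_1^2+x_2^2+x_3^2+x_4^2-x_0^2)+x_1^3+x_2^3+x_3^3+x_4^3=0\,.$$
At a singular point, we would have $x_i\in\{0,-2x_0\}$ for $i\geq1$ and $\sum_{i\geq1}x_i^2=3x_0^2$. This is impossible, so $X$ is smooth. It contains the line $x_0=x_1+x_2=x_3+x_4=0$.

For $x_0=1$, the equation reads $\sum_{i\geq1}h(x_i)=3$ with $h(t):=t^3+3t^2$. On $[-2,1]$, the function $h$ is non-negative, and it takes the value $4$ at both ends. Hence, $X(\bbR)$ does not meet the boundary of the cube $[-2,1]^4$. The point $(2:1:1:-1:-1)$ lies inside the cube and the line lies outside. So $X(\bbR)$ is disconnected and $\#X(\bbQ)/R\geq2$.

Over a number field $K$ with $r$ real places, weak approximation \cite{Ha} and Theorem \ref{main} give
$$2^r\leq\#X(K)/R<\infty\,.$$
Thus, the number of classes is unbounded as $K$ varies.
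\end{ex}

\end{document}
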